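# Commutators in Quaternion Algebras over Number Fields: Width Two and the Failure of Ore's Property

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every element of a non-abelian finite simple group is a commutator, and the same holds for the simple groups attached to split algebraic groups over infinite fields. We show that this fails for anisotropic groups over number fields, and we settle the problem in type $A_1$. For every quaternion division algebra $D$ over a number field, we determine the commutators in $\mathrm{SL}_1(D)$ and prove that the commutator width is exactly two. We then classify the algebras for which $\mathrm{SL}_1(D)/\{\pm1\}$ is a simple group containing a non-commutator. An explicit example is an element of order $15$ over the real subfield of the $60$th cyclotomic field.

## 1 Introduction

### 1.1 Ore's problem for groups of rational points

The *commutator width* of a group is the least $n$ such that each element of its derived subgroup is a product of $n$ commutators $[A,B]=ABA^{-1}B^{-1}$. A group has *Ore's property* if all its elements are commutators.

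Ore's property holds for non-abelian finite simple groups [LOST], for compact connected semisimple Lie groups [Go], and for connected semisimple groups over algebraically closed fields [Re]. It also holds for $\mathrm{PSL}_n$ [Th] and the other simple Chevalley groups [EG] over infinite fields. There are infinite simple groups without it [BG, Mu], but these examples are not groups of rational points.

The proofs for Chevalley groups use unipotent elements, which an anisotropic group in characteristic zero lacks; see the surveys [KBKP, GKP] for this circle of problems. To our knowledge, it has been open whether every simple group of the form $\mathbf G(k)/\text{centre}$, with $\mathbf G$ a simply connected simple algebraic group over a number field $k$, has Ore's property.

The anisotropic groups of type $A_1$ come from quaternion division algebras $D$ over $k$. Put
$$G=\mathrm{SL}_1(D)=\{A\in D:\operatorname{Nrd}A=1\},\qquad \overline G=G/\{\pm1\}.$$
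Platonov and Rapinchuk determined the derived subgroup of $G$. Margulis [Ma] proved that $\overline G$ is simple when $D$ is ramified at no finite place; otherwise it is not simple. See [PR, Chapter 9] for both results. We answer the following questions.

- **(Q1)** Which elements of $G$ are commutators?
- **(Q2)** What is the commutator width of $G$?
- **(Q3)** When $\overline G$ is simple, does it have Ore's property?

### 1.2 Approach through Markoff and Châtelet surfaces

By Fricke's identity, the traces $x,y,z$ of $A,B,AB$ satisfy
$$x^2+y^2+z^2-xyz=\operatorname{tr}[A,B]+2. \tag{1.1}$$
Ghosh, Meiri and Sarnak [GMS] used this Markoff equation to find reciprocity obstructions to the commutator equation in $\mathrm{SL}_2(\mathbb Z[1/p])$.

The closest earlier work is that of Bandman, Kunyavskiĭ and Skorobogatov [BKS], on the split group $\mathrm{SL}_2$ over a field. They describe the variety $[A,B]=C$ as an open subset of a conic bundle over the surface (1.1). Using the Brauer groups computed in [CTWX, LM], they show that over a number field weak approximation can fail only if $\operatorname{tr}C+2$ is a square. In the split case this variety always has a rational point.

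Our reduction in Section 2 is the version of theirs for a division algebra, and the Brauer classes are the ones in these papers. What is new is that the classes now obstruct the existence of solutions. We evaluate them at all places, and we treat $C$ and $-C$ together, as (Q3) requires.

### 1.3 Summary of results

Write $G_v=\mathrm{SL}_1(D\otimes k_v)$. Theorem 4.1 answers (Q1): a non-central $C\in G$ is a commutator exactly when it is one in each $G_v$ and, if $\operatorname{tr}C+2$ is a square, one reciprocity condition holds. Our first main theorem answers (Q2).

**Theorem 1.1** (commutator width; Theorem 4.4). *For every quaternion division algebra $D$ over a number field, the commutator width of $G$ is exactly $2$. Moreover, some element of $G$ is a commutator in every $G_v$ but not in $G$.*

Our second main theorem answers (Q3).

**Theorem 1.2** (classification; Theorem 5.1). *Let $D$ be a quaternion division algebra over a number field $k$, ramified at no finite place. The simple group $\overline G$ fails to have Ore's property if and only if all of the following hold:*

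- **(O1)** *$-1$ is a square in $k_v$ for every place $v$ above $2$;*
- **(O2)** *no finite place of $k$ has residue field $\mathbb F_3$;*
- **(O3)** *$D$ splits at some real place of $k$.*

The sufficiency of (O1)–(O3) uses Kai's theorem on prime values of linear forms [Kai]. Nothing else in the paper depends on that theorem. In particular, the following counterexample does not.

**Proposition 1.3** (an explicit non-commutator; Section 5.3). *Let $\zeta=e^{2\pi i/60}$ and $k=\mathbb Q(\zeta+\zeta^{-1})$. Let $D$ be ramified exactly at the two real places induced by $\zeta\mapsto\zeta$ and $\zeta\mapsto\zeta^{11}$. Then $G$ contains an element of order $15$ whose image in the simple group $\overline G$ is not a commutator.*

## 2 The commutator equation in a quaternion algebra

### 2.1 Conventions and standard facts

We write $\operatorname{tr}$ for the reduced trace, and $(a,b)$ for the Brauer class of the quaternion algebra with generators $I^2=a$, $J^2=b$, $IJ=-JI$. Brauer groups are written additively, and $(a,b)_v\in\mathbb Z/2$ is the local invariant at a place $v$ of $k$.

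Let $\operatorname{Ram}D$ be the set of places at which $D$ is ramified. A finite place is *dyadic* if it lies above $2$, and *odd* otherwise. Its valuation ring is $\mathcal O_v$, with uniformizer $\pi$. We use the following facts [Vo, PR].

- **(F1)** A quaternion class over $k$ is determined by its local invariants. These vanish almost everywhere and sum to zero. Every finite set of non-complex places of even cardinality occurs as $\operatorname{Ram}D$.
- **(F2)** If $t\in k$ and $t^2-4$ is a non-square at each place of $\operatorname{Ram}D\ne\varnothing$, then $k(\sqrt{t^2-4})$ embeds in $D$. Hence $G$ has an element of trace $t$.
- **(F3)** At a finite place, the elements of $1+4\pi\mathcal O_v$ are squares. If $k_v(\sqrt a)/k_v$ is an unramified quadratic extension, then $(a,b)_v=v(b)\bmod 2$.
- **(F4)** The group $G$ is dense in every finite product of groups $G_v$, since the quadric $\operatorname{Nrd}=1$ is rational. For any place $v_0$, the field $k$ is dense in the adeles away from $v_0$.

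### 2.2 A criterion in one variable

In this subsection $D$ is any quaternion algebra over a field $F$ of characteristic zero.

**Definition 2.1.** Let $t\in F\setminus\{\pm2\}$, and put
$$d=t-2,\qquad P(x)=(x^2-4)(x^2-t-2).$$
An element $x\in F$ is *admissible* for $t$ if $P(x)\neq0$ and
$$(d,\,x^2-4)=(d,\,x^2-t-2)=[D].$$

**Proposition 2.2** (trace criterion). *Let $C\in \mathrm{SL}_1(D)$ have trace $t\neq\pm2$. If an admissible $x$ exists, then $C$ is a commutator in $\mathrm{SL}_1(D)$. If $D$ is a division algebra, the converse holds.*

*Proof.* For $x\in F$ put $a=x^2-4$ and $b=t+2-x^2$, so that $a+b=d$. If $ab\ne0$, the identity $(a,b)=(a+b,-ab)$ gives
$$(a,b)=(d,P(x)). \tag{2.1}$$
In that case $(a,b)=0$ if and only if there are $y,z\in F$ with
$$y^2-xyz+z^2=b, \tag{2.2}$$
because the left side equals $(z-xy/2)^2-a(y/2)^2$.

Suppose that $x$ is admissible. By (2.1) we can solve (2.2). Since $[D]=(a,d)$, we can choose anticommuting $I,J\in D$ with $I^2=a$ and $J^2=d$. Put
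$$A=\frac{x+I}{2},\qquad B=\frac y2+\frac{2z-xy}{2a}\,I+I^{-1}J.$$
Then $\operatorname{Nrd}A=1$ and $\operatorname{Nrd}B=-b/a+d/a=1$. The traces of $A,B,AB$ are $x,y,z$, so $[A,B]$ has trace $t$ by (1.1). As $t\neq\pm2$, it is conjugate to $C$ under $D^\times$. Conjugation preserves $\mathrm{SL}_1(D)$, so $C$ is a commutator.

Conversely, let $D$ be a division algebra and $C=[A,B]$. Let $x,y,z$ be the traces of $A,B,AB$. The element $I=2A-x$ is non-central and $I^2=a$, so $a$ is not a square. The element $E=AB-BA=(C-1)BA$ has trace zero, anticommutes with $I$, and satisfies $E^2=-\operatorname{Nrd}(C-1)=d$. Thus $[D]=(a,d)$.

Equation (1.1) is the same as (2.2). If $b\ne0$, then (2.1) shows that $x$ is admissible. If $b=0$, then $a=d$ and $t+2$ is a nonzero square. In this case $[D]=(d,d)=(d,-1)$, and $0$ is admissible. ∎

In a division algebra, the only elements of norm $1$ and trace $\pm2$ are $\pm1$. So Proposition 2.2 covers all non-central elements.

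### 2.3 Châtelet surfaces

The existence of global solutions will come from the following theorem.

**Theorem 2.3** (Colliot-Thélène, Sansuc and Swinnerton-Dyer [CTSS, Theorem 8.11]; see also [Sk, Chapter 7]). *Let $k$ be a number field, $d\in k^\times$ a non-square, and $P\in k[x]$ separable of degree $4$. Let $S$ be a smooth projective model of $Y^2-dZ^2=P(x)$. Then $S(k)$ is dense in the set of points of $\prod_vS(k_v)$ orthogonal to $\operatorname{Br}S$ under the Brauer–Manin pairing.*

We also need the standard description of $\operatorname{Br}S$ [Sk, Section 7.1]. For each monic divisor $Q$ of $P$ of even degree, the class $(d,Q(x))$ belongs to $\operatorname{Br}S$. These classes generate $\operatorname{Br}S$ modulo $\operatorname{Br}k$.

## 3 Local computations

From now on $D$ is a quaternion division algebra over a number field $k$. Admissibility over $k_v$ refers to $D_v=D\otimes k_v$.

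### 3.1 Local commutators

Let $v$ be a finite ramified place. The function $v\circ\operatorname{Nrd}$ is a valuation on $D_v$ with commutative residue field. Define the *level* of $C\in G_v$ by
$$\lambda_v(C)=v(\operatorname{Nrd}(C-1))=v(\operatorname{tr}C-2),$$
with $\lambda_v(1)=\infty$. The elements of positive level form the kernel of the reduction map from $G_v$ to the multiplicative group of the residue field. So every product of commutators has positive level.

Elements of level $1$ exist. Indeed, for $t=2+\pi$ the polynomial $X^2-tX+1$ is Eisenstein in $X-1$, and every quadratic extension of $k_v$ embeds in $D_v$.

**Lemma 3.1** (local solvability). *Let $C\in G_v$ have trace $t\ne\pm2$. An admissible $x\in k_v$ exists, and hence $C$ is a commutator in $G_v$, in each of the following cases:*

1. *$D_v$ is split;*
2. *$v$ is real and ramified;*
3. *$v$ is finite and ramified, and $\lambda_v(C)$ is odd.*

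*Proof.* (1) For $|x|_v$ large, both factors of $P(x)$ are squares.

(2) Here $|t|<2$, so $x=0$ is admissible.

(3) Let $q$ be the cardinality of the residue field of $k_v$. Let $\xi$ be a root of unity of order $q+1$. It generates the unramified quadratic extension of $k_v$ and has norm $1$. Put $x=\xi+\xi^{-1}$. Then $a=x^2-4=(\xi-\xi^{-1})^2$ is a unit, and $k_v(\sqrt a)=k_v(\xi)$.

Since $v(d)$ is odd, $(a,d)_v=1$ by (F3). Since $v(d)>0$, the element $b=d-a$ is a unit, so $(a,b)_v=0$. By (2.1), $x$ is admissible. ∎

### 3.2 A classification of the local invariants

Suppose now that $t+2=s^2$ with $s\in k\setminus\{0,\pm2\}$, so that $d=s^2-4$.

**Definition 3.2.** For an admissible $x\in k_v$, put
$$\beta_v(x)=\bigl(d,\,(x-2)(x-s)\bigr)_v .$$
Let $\mathcal B_v(s)\subseteq\mathbb Z/2$ be the set of values of $\beta_v$ on the admissible elements of $k_v$.

The definition of admissibility gives
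$$\beta_v(x)=\bigl(d,\,(x+2)(x+s)\bigr)_v,\qquad \mathcal B_v(-s)=\mathcal B_v(s)+\operatorname{inv}_vD. \tag{3.1}$$

**Proposition 3.3** (the sets $\mathcal B_v$).

- **(L1)** *If $D_v$ is split, then $0\in\mathcal B_v(s)$. If moreover $d$ is a square in $k_v$, then $\mathcal B_v(s)=\{0\}$.*
- **(L2)** *Let $v$ be real and $|s|<2$ at $v$. Then $\mathcal B_v(s)=\{1\}$ if $v$ is ramified and $s<0$ at $v$. Otherwise $\mathcal B_v(s)=\{0\}$.*
- **(L3)** *If $v$ is finite and $|s-2|_v<|16|_v$, then $\mathcal B_v(s)\subseteq\{0\}$.*
- **(L4)** *If $v$ is odd, $D_v$ is split and $v(s)\le0$, then $\mathcal B_v(s)=\{0\}$.*
- **(L5)** *Let $v$ be odd, $D_v$ split and $v(s)>0$. Then $\mathcal B_v(s)=\{0\}$ if $-1$ is a square in $k_v$, and $\mathcal B_v(s)=\{0,1\}$ otherwise.*

*Proof.* (L1) For $|x|_v$ large, $x$ is admissible and $(x-2)(x-s)$ is a square. The second assertion is immediate.

(L2) Here $d<0$. If $D_v$ is split, admissibility means $|x|>2$, and then $(x-2)(x-s)>0$. If $v$ is ramified, it means $|x|<|s|$, and then $(x-2)(x-s)$ has the sign of $s$.

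(L3) At least one of $|x-2|_v$ and $|x+2|_v$ is at least $|4|_v$. Accordingly $(x-s)/(x-2)$ or $(x+s)/(x+2)$ lies in $1+4\pi\mathcal O_v$, and so is a square. Now use Definition 3.2 or the first formula of (3.1).

(L4) If $v(s)<0$, then $d$ is a square. If $s\equiv\pm2\pmod\pi$, apply (L3) and (3.1). In the remaining case $d$ is a unit, which we may assume to be a non-square, and $\pm2,\pm s$ are distinct modulo $\pi$.

Let $x$ be admissible, so that $v(x^2-4)$ and $v(x^2-s^2)$ are even. If $v(x)<0$, then $(x-2)(x-s)$ has valuation $2v(x)$. If $v(x)\ge0$, at most one of $x\pm2$, $x\pm s$ is a non-unit, so all four have even valuation. In both cases $\beta_v(x)=0$.

(L5) Here $d\equiv-4\pmod\pi$, so the first case follows from (L1). In the second case $k_v(\sqrt d)$ is the unramified quadratic extension. Take $x=0$ if $v(s)=1$, and $x=\pi$ if $v(s)>1$. Then $x\pm2$ are units and $v(x\pm s)=1$. So $x$ is admissible and $\beta_v(x)=1$. ∎

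By (L4), $\mathcal B_v(s)=\{0\}$ for almost all $v$. Hence the sumset $\sum_v\mathcal B_v(s)$ is defined.

### 3.3 Dyadic places

The next lemma compares the invariants of $C$ and $-C$.

**Lemma 3.4.** *Let $v$ be a dyadic place at which $D$ splits and $-1$ is not a square. Let $s,s'\in k^\times$ satisfy $s^2+s'^2=4$. Then $\mathcal B_v(s)=\{0,1\}$ or $\mathcal B_v(s')=\{0,1\}$.*

*Proof.* Put $u=s'/(2+s)$ and $u'=s/(2+s')$. Then $(1+u)(1+u')=2$, so one of the two factors has positive valuation. By symmetry, assume that $u\equiv1\pmod\pi$. Then
$$s=2\,\frac{1-u^2}{1+u^2},\qquad v(u^4-1)\geq2.$$
Let $N\subset k_v^\times$ be the group of norms from $k_v(\sqrt{-1})$, which has index $2$. Since $d=-s'^2$, we have $(d,c)_v=0$ exactly when $c\in N$.

We claim that there is $\sigma\in N$ for which both $1+\sigma$ and $1+\sigma u^4$ lie in $k_v^\times\setminus N$.

If $k_v(\sqrt{-1})/k_v$ is unramified, take $\sigma=-1+\pi$. This is a unit, and both $1+\sigma$ and $1+\sigma u^4$ have valuation $1$.

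If the extension is ramified, choose $\pi\in N$. Some unit lies outside $N$, and every unit is a square modulo $\pi$, so some element of $1+\pi\mathcal O_v$ lies outside $N$. By (F3) there is a largest $j\ge1$ such that $1+\pi^jc\notin N$ for some unit $c$. Then $1+\pi^{j+1}\mathcal O_v\subset N$. Choose a unit $c_0$ with $c_0^2\equiv c\pmod\pi$, and put $\sigma=\pi^jc_0^2\in N$. Both $1+\sigma$ and $1+\sigma u^4$ are congruent to $1+\pi^jc$ modulo $\pi^{j+1}$, so neither is in $N$. This proves the claim.

Put $\rho=\sigma u^2\in N$. We have $\rho\ne1$, since $1+u^{-2}\in N$. For $x=2(1+\rho)/(1-\rho)$ one finds
$$x+2=\frac4{1-\rho},\qquad x-2=\frac{4\rho}{1-\rho},$$
$$x-s=\frac{4u^2(1+\sigma)}{(1-\rho)(1+u^2)},\qquad x+s=\frac{4(1+\sigma u^4)}{(1-\rho)(1+u^2)}.$$
As $1+u^2\in N$, the elements $x^2-4$ and $x^2-s^2$ are in $N$, while $(x-2)(x-s)$ is not. So $1\in\mathcal B_v(s)$, and (L1) completes the proof. ∎

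## 4 Commutator width

### 4.1 The set of commutators

**Theorem 4.1** (local-global criterion). *Let $C\in G\setminus\{\pm1\}$ have trace $t$. Then $C$ is a commutator in $G$ if and only if both of the following hold:*

- **(H1)** *$C$ is a commutator in $G_v$ for each finite ramified place $v$;*
- **(H2)** *if $t+2=s^2$ with $s\in k$, then $0\in\sum_v\mathcal B_v(s)$.*

*Proof.* Let $C$ be a commutator. Then (H1) is clear, and Proposition 2.2 gives an admissible $x\in k$. If $t+2=s^2$, then $\sum_v\beta_v(x)=0$ by (F1), which is (H2).

Conversely, assume (H1) and (H2). By Proposition 2.2 and Lemma 3.1, there is an admissible $x_v\in k_v$ for every $v$. If $t+2=s^2$, choose these elements so that $\sum_v\beta_v(x_v)=0$.

Admissibility at a ramified place shows that $d$ is not a square. The polynomial $P$ is separable, since $t\neq\pm2$. Let $S$ be as in Theorem 2.3, chosen to contain the open set $P(x)\ne0$ of the affine surface. Since $(d,P(x_v))_v=0$, there is a point $M_v\in S(k_v)$ with first coordinate $x_v$.

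The class $(d,P(x))$ vanishes on $S$. So, modulo constants, $\operatorname{Br}S$ is generated by $\mathscr A=(d,x^2-4)$, together with $(d,(x-2)(x-s))$ when $t+2=s^2$. The point $(M_v)$ is orthogonal to $\mathscr A$ because $\mathscr A(M_v)=[D_v]$ for all $v$. It is orthogonal to the second class by the choice of the $x_v$.

Take a finite set $T\supseteq\operatorname{Ram}D$ of places such that $\mathscr A$ vanishes on $S(k_v)$ for all $v\notin T$. By Theorem 2.3 there is $M\in S(k)$ as close as we wish to $M_v$ for all $v\in T$. We may therefore assume that $M$ lies in the open set above and that $\mathscr A(M)$ has the same invariant as $D$ at every place. Then $\mathscr A(M)=[D]$ by (F1). So the first coordinate of $M$ is admissible, and Proposition 2.2 applies. ∎

For completeness, $-1$ is a commutator exactly when $[D]=(-1,-1)$. Indeed, two anticommuting elements of $G$ have trace zero, and so have square $-1$.

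### 4.2 Two commutators suffice

**Proposition 4.2.** *If $C\in G$ has positive level at every finite ramified place, then $C$ is a product of two commutators in $G$.*

*Proof.* Fix a finite place $v_0$ at which $D$ splits. We look for $A,B\in G$ such that $C'=[A,B]^{-1}C$ satisfies the following conditions:

1. $\lambda_v(C')=1$ at each finite ramified place $v$;
2. $\operatorname{tr}C'+2$ is not a square in $k_{v_0}$.

These are open conditions on $(A,B)$ at finitely many distinct places. By (F4), it suffices to satisfy each of them locally.

Let $v$ be finite and ramified. If $\lambda_v(C)=1$, take $A=B=1$. Otherwise $\lambda_v(C)\ge2$. By Lemma 3.1(3), there is a commutator $[A,B]\in G_v$ of level $1$. Then $C-[A,B]$ has valuation $1$, so $\lambda_v(C')=1$.

At $v_0$, the elements $C'\in G_{v_0}\cong\mathrm{SL}_2(k_{v_0})$ satisfying (2) form a nonempty open set, which is Zariski dense. So one of them has $\operatorname{tr}(CC'^{-1})\ne\pm2$. By Lemma 3.1(1), $CC'^{-1}$ is then a commutator.

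We thus obtain $A,B\in G$ satisfying (1) and (2). By (2), $C'\ne\pm1$ and (H2) is vacuous for $C'$. By (1) and Lemma 3.1(3), (H1) holds. So $C'$ is a commutator by Theorem 4.1. ∎

### 4.3 One commutator does not suffice

**Proposition 4.3.** *There is $C\in G$ which is a commutator in every $G_v$ but not in $G$.*

*Proof.* Fix $v_1\in\operatorname{Ram}D$. Put $\epsilon_{v_1}=-1$, and $\epsilon_v=1$ for the other ramified places. Let $T$ consist of the ramified, dyadic and archimedean places. Choose a place $v_0\notin T$ at which $-1$ is a square.

Impose on $s$ the following nonempty open conditions in $k_v^\times$, for $v\in T$:

- if $v$ is finite and ramified, $|\epsilon_vs-2|_v<|16|_v$ and $v(s^2-4)$ is odd;
- if $v$ is real and ramified, $0<\epsilon_vs<2$;
- if $D_v$ is split, $s^2-4$ is a nonzero square.

Applying (F4) to $1/s$, we find $s\in k^\times$ satisfying these conditions, with $v(s)\leq0$ for all $v\notin T\cup\{v_0\}$.

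By (F2) there is $\gamma\in G$ of trace $s$. Put $C=\gamma^2$. Its trace is $t=s^2-2\ne\pm2$, and Lemma 3.1 shows that $C$ is a commutator in every $G_v$. In particular, all the sets $\mathcal B_v(s)$ are nonempty.

At the ramified places, (L2), (L3) and (3.1) give $\mathcal B_{v_1}(s)=\{1\}$ and $\mathcal B_v(s)=\{0\}$ for $v\ne v_1$. At all other places, (L1), (L4) and (L5) give $\mathcal B_v(s)=\{0\}$. So (H2) fails. ∎

### 4.4 The first main theorem

**Theorem 4.4** (Theorem 1.1). *The derived subgroup of $G$ consists of the elements that have positive level at all finite ramified places. Each of them is a product of two commutators. Some of them are commutators in every $G_v$ but not in $G$. In particular, the commutator width of $G$ is $2$.*

*Proof.* Products of commutators have positive level, by Section 3.1. The rest follows from Propositions 4.2 and 4.3. ∎

The first sentence of the theorem is the result of Platonov and Rapinchuk mentioned in Section 1.1. We did not use it in the proof.

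## 5 Ore's property for the simple quotient

### 5.1 The second main theorem

In this section $\operatorname{Ram}D$ consists of real places. Then $\overline G$ is simple [Ma], and its commutator width is at most $2$ by Theorem 4.4.

**Theorem 5.1** (Theorem 1.2). *The commutator width of $\overline G$ is $2$ if* (O1), (O2) *and* (O3) *all hold. Otherwise it is $1$.*

### 5.2 Reduction to points on a circle

The image of $C\in G\setminus\{\pm1\}$ in $\overline G$ is a commutator exactly when $C$ or $-C$ is a commutator in $G$. Condition (H1) is now vacuous.

If neither $C$ nor $-C$ is a commutator, Theorem 4.1 shows that $2+t=s^2$ and $2-t=s'^2$ for some $s,s'\in k^\times$. Conversely, let $s,s'\in k^\times$ satisfy $s^2+s'^2=4$, and put $t=s^2-2$. Then $t^2-4=-(ss')^2$ is negative at every real place, so $t$ is the trace of an element of $G$ by (F2).

Thus $\overline G$ contains a non-commutator if and only if there are $s,s'\in k^\times$ with
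$$s^2+s'^2=4,\qquad \sum_v\mathcal B_v(s)=\sum_v\mathcal B_v(s')=\{1\}. \tag{5.1}$$
Note that (5.1) forces all the sets $\mathcal B_v(s)$ and $\mathcal B_v(s')$ to be singletons.

**Lemma 5.2.** *Assume* (O1). *Let $s,s'\in k^\times$ satisfy $s^2+s'^2=4$ and the following conditions:*

1. *$-1$ is a square at every finite place $v$ with $v(s)>0$ or $v(s')>0$;*
2. *each of $s$ and $s'$ is negative at an odd number of places of $\operatorname{Ram}D$.*

*Then* (5.1) *holds.*

*Proof.* The elements $s^2-4$ and $s'^2-4$ are both $-1$ modulo squares. So all finite places contribute $\{0\}$, by (L1), (L4) and (L5), and so do the complex places. The real places contribute $\{1\}$ in total, by (L2) and (2). ∎

### 5.3 Proof of Proposition 1.3

Put $s=\zeta^2+\zeta^{-2}$ and $s'=\zeta^{13}+\zeta^{-13}$. These equal $2\cos12^\circ$ and $2\cos78^\circ$, so $s^2+s'^2=4$.

Both are units. Indeed, up to roots of unity they equal $1-(-\zeta^4)$ and $1-(-\zeta^{26})$. The roots of unity $-\zeta^4$ and $-\zeta^{26}$ have orders $30$ and $15$, which are not prime powers.

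We have $k(\sqrt{-1})=\mathbb Q(\zeta)$. The decomposition group at $2$ in $(\mathbb Z/4)^\times\times(\mathbb Z/15)^\times$ is $(\mathbb Z/4)^\times\times\{1,2,4,8\}$. It does not contain complex conjugation, so (O1) holds.

At the first ramified place, $s$ and $s'$ are positive. At the second they equal $2\cos132^\circ$ and $2\cos138^\circ$, which are negative. So Lemma 5.2 applies. An element of $G$ of trace $s^2-2=\zeta^4+\zeta^{-4}$ has order $15$, and its image in $\overline G$ is not a commutator. ∎

### 5.4 Proof of Theorem 5.1: necessity

Suppose that (5.1) holds. Lemma 3.4 gives (O1).

Let $v$ be an odd place at which $-1$ is not a square. By (L5), $v(s)\le0$ and $v(s')\le0$. If either valuation were negative, then $(s'/s)^2\equiv-1\pmod\pi$, which is impossible. So $s$ and $s'$ are units at $v$.

In $\mathbb F_3$ the element $-1$ is not a square, and $4$ is not a sum of two nonzero squares. This gives (O2).

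We have also shown that $(-1,s)_v=0$ at all finite places. By (F1), $s$ is negative at an even number of real places. On the other hand, (L1) shows that the singleton $\mathcal B_v(s)$ is $\{0\}$ at every place where $D$ splits. So (L2) and (5.1) show that $s$ is negative at an odd number of places of $\operatorname{Ram}D$. Some real place therefore lies outside $\operatorname{Ram}D$, which is (O3). ∎

### 5.5 Proof of Theorem 5.1: sufficiency

We use the following qualitative case of Kai's asymptotic formula, which extends the theorem of Green, Tao and Ziegler to number fields.

**Theorem 5.3** ([Kai]). *Let $\psi_1,\dots,\psi_m\in\mathcal O_k[X,Y]$ be pairwise non-proportional linear forms. Suppose that for each prime ideal $\mathfrak p$, the product $\psi_1\cdots\psi_m$ takes a value outside $\mathfrak p$ on $\mathcal O_k^2$. Then each nonempty open convex cone in $(k\otimes\mathbb R)^2$ contains a point of $\mathcal O_k^2$ at which every $\psi_i$ generates a nonzero prime ideal.*

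Assume (O1)–(O3). Choose $v_1\in\operatorname{Ram}D$ and a real place $v_2\notin\operatorname{Ram}D$. Consider the forms
$$X,\qquad Y,\qquad X+2Y,\qquad X-2Y.$$
They satisfy the hypothesis of Theorem 5.3. At a dyadic prime, take $X=Y=1$. At an odd prime, take $X=1$ and $Y\not\equiv0,\pm\frac12$, which is possible by (O2).

Apply the theorem to the cone defined by
$$X>0,\quad X+2Y<0\quad\text{at }v_1\text{ and }v_2,\qquad\qquad 0<2Y<X\quad\text{at the other real places}.$$
In this cone $X$ and $X-2Y$ are totally positive, while $Y$ and $X+2Y$ are negative exactly at $v_1$ and $v_2$.

Let $\psi$ be one of the four resulting values, and let $\mathfrak p=(\psi)$. We claim that $-1$ is a square in $k_{\mathfrak p}$. This is (O1) if $\mathfrak p$ is dyadic, so let $\mathfrak p$ be odd. The class $(-1,\psi)$ has invariant zero at the dyadic places, by (O1), and at the odd places other than $\mathfrak p$. Its real invariants sum to zero. By (F1) its invariant at $\mathfrak p$ is zero as well, and the claim follows from (F3).

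Finally, put
$$s=\frac{2(X-2Y)(X+2Y)}{X^2+4Y^2},\qquad s'=\frac{8XY}{X^2+4Y^2}.$$
Then $s^2+s'^2=4$. A finite place with $v(s)>0$ or $v(s')>0$ is dyadic or is one of the four primes above, so $-1$ is a square there. Both $s$ and $s'$ are negative exactly at $v_1$ and $v_2$, and only $v_1$ is ramified. Lemma 5.2 now gives (5.1). ∎

## 6 Consequences and future

### 6.1 Consequences for the simple groups

**Corollary 6.1.** *Let $D$ be ramified at no finite place.*

1. *Every element of $G$ is a commutator or a square.*
2. *If $k$ has at most three real places, then $\overline G$ has Ore's property.*
3. *If* (O1)–(O3) *hold, then no conjugacy class $\mathcal C$ of $\overline G$ satisfies $\mathcal C^2=\overline G$. So the analogue of Thompson's conjecture also fails.*

*Proof.* (1) A non-central non-commutator $C$ has $t+2=s^2$ by Theorem 4.1. It is then the square of $(1+C)/s\in G$. The element $-1$ is the square of any element of trace zero, and such elements exist by (F2).

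(2) Under (O1), the class $(-1,-1)$ is ramified exactly at the real places, so their number is even. Since $|\operatorname{Ram}D|\ge2$, condition (O3) then requires at least four real places.

(3) Such a class would be closed under inversion, because $1\in\mathcal C^2$. Every element of $\mathcal C^2$ would then be a commutator. ∎

The bound in (2) is sharp. The field $\mathbb Q(\sqrt2,\sqrt7)$ satisfies (O1) because $-7$ is a square in $\mathbb Q_2$, and it satisfies (O2) because $3$ is inert in $\mathbb Q(\sqrt2)$. Any algebra ramified at exactly two of its four real places, and nowhere else, gives a simple group of commutator width $2$.

### 6.2 Future topics

**Division algebras of higher degree.** Proposition 2.2 is special to quaternion algebras. We do not know whether $\mathrm{SL}_1(D)$ has commutator width at most $2$ for division algebras of higher degree over number fields.

**Other anisotropic groups.** The obstruction found here lives on the squares in $G$, and it needs both ramified and split real places to survive in $\overline G$. It would be interesting to know whether Ore's property can fail for a simple group of higher absolute rank, such as a projective spin group of a definite quadratic form.

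## References

- [BG] J. Barge, É. Ghys, Cocycles d'Euler et de Maslov, *Math. Ann.* 294 (1992).
- [BKS] T. Bandman, B. Kunyavskiĭ, A. N. Skorobogatov, Birational properties of word varieties, arXiv:2504.15461.
- [CTSS] J.-L. Colliot-Thélène, J.-J. Sansuc, P. Swinnerton-Dyer, Intersections of two quadrics and Châtelet surfaces I, II, *J. Reine Angew. Math.* 373, 374 (1987).
- [CTWX] J.-L. Colliot-Thélène, D. Wei, F. Xu, Brauer–Manin obstruction for Markoff surfaces, *Ann. Sc. Norm. Super. Pisa Cl. Sci.* 21 (2020).
- [EG] E. W. Ellers, N. Gordeev, On the conjectures of J. Thompson and O. Ore, *Trans. Amer. Math. Soc.* 350 (1998).
- [GKP] N. Gordeev, B. Kunyavskiĭ, E. Plotkin, Geometry of word equations in simple algebraic groups over special fields, *Russian Math. Surveys* 73 (2018).
- [GMS] A. Ghosh, C. Meiri, P. Sarnak, Commutators in $\mathrm{SL}_2$ and Markoff surfaces I, *New Zealand J. Math.* 52 (2021).
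- [Go] M. Gotô, A theorem on compact semi-simple groups, *J. Math. Soc. Japan* 1 (1949).
- [Kai] W. Kai, Linear patterns of prime elements in number fields, arXiv:2306.16983.
- [KBKP] A. Kanel-Belov, B. Kunyavskiĭ, E. Plotkin, Word equations in simple groups and polynomial equations in simple algebras, *Vestnik St. Petersburg Univ. Math.* 46 (2013).
- [LM] D. Loughran, V. Mitankin, Integral Hasse principle and strong approximation for Markoff surfaces, *Int. Math. Res. Not.* (2021).
- [LOST] M. W. Liebeck, E. A. O'Brien, A. Shalev, P. H. Tiep, The Ore conjecture, *J. Eur. Math. Soc.* 12 (2010).
- [Ma] G. A. Margulis, On the multiplicative group of a quaternion algebra over a global field, *Soviet Math. Dokl.* 21 (1980).
- [Mu] A. Muranov, Finitely generated infinite simple groups of infinite commutator width, *Internat. J. Algebra Comput.* 17 (2007).
- [PR] V. Platonov, A. Rapinchuk, *Algebraic Groups and Number Theory*, Academic Press, 1994.
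- [Re] R. Ree, Commutators in semi-simple algebraic groups, *Proc. Amer. Math. Soc.* 15 (1964).
- [Sk] A. N. Skorobogatov, *Torsors and Rational Points*, Cambridge University Press, 2001.
- [Th] R. C. Thompson, Commutators in the special and general linear groups, *Trans. Amer. Math. Soc.* 101 (1961).
- [Vo] J. Voight, *Quaternion Algebras*, Springer, 2021.
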